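\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Exp}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ent}{\mathbf H}
\newcommand{\Rel}{\mathcal R}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rank}{rank}

\title[Anticoncentration of Bernoulli determinants]{Superexponential anticoncentration of random Bernoulli determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_n$ be an $n\times n$ matrix of independent uniform signs. We prove that $\Prob\{\det M_n=x\}\le(2+o_n(1))^n/\sqrt{n!}$ uniformly in $x\ne0$. The bound is optimal and confirms a conjecture of Vu. It also holds for $x=0$ once matrices with a short integer null vector are removed. As consequences, dependencies among boundedly many rows or columns account for the singularity probability to every exponential order, and typically $(1/2+o_n(1))n$ sign changes are needed to make $M_n$ singular.
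\end{abstract}

\maketitle

\section{Introduction}

Let $M_n$ be an $n\times n$ matrix whose entries are independent and uniform on $\{-1,1\}$. Its determinant is a multiple of $2^{n-1}$ and has second moment $n!$, so about $2^{-n}\sqrt{n!}$ values are available to it. How likely can a single value be?

The value zero has a long history. Koml\'os \cite{Komlos} proved that its probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} obtained an exponential bound. After improvements in \cite{TV1,TV2,BVW}, Tikhomirov \cite{T} found the correct rate $(1/2+o_n(1))^n$. Jain, Sah and Sawhney \cite{JSS} determined the leading term for non-uniform discrete entries. Recently Hu, Song and Wu \cite{HSW} showed that for signs the probability is $(2+o_n(1))n^22^{-n}$.

These probabilities are exponential because two rows may coincide. In the absence of such a local cause, the determinant is expected to be far less concentrated. Vu \cite[Section~6]{Vu21}, following a suggestion of Kalai, conjectured that
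\begin{equation}\label{eq:conj}
\Prob\{\det M_n=x\}\le n^{-(1/2+o_n(1))n}\qquad\text{for every }x\neq0.
\end{equation}
For $x=0$, the corresponding prediction is that dependencies among two, three, four, \dots\ rows or columns describe singularity with ever smaller exponential errors; see \cite{AD} and \cite[Section~2]{Vu21}. The limit law of $\log|\det M_n|$ is known \cite{NV}, as is much about the cokernel of a random integer matrix \cite{NW}. To our knowledge, however, the published upper bounds in both problems are only exponential.

We prove both predictions. A \emph{null vector} of a square matrix $M$ is a non-zero vector $v$ such that $Mv=0$ or $v^\top M=0$.

\begin{theoremA}
For all sufficiently large $n$ and every integer $x$,
\begin{multline*}
\Prob\big\{\det M_n=x,\text{ and }M_n\text{ has no integer null vector}\\
\text{of Euclidean length at most }\exp(n^{0.995})\big\}
\le\frac{2^n}{\sqrt{n!}}\exp(n^{0.995}).
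\end{multline*}
\end{theoremA}

For $x\ne0$ the condition on null vectors is automatic, so \eqref{eq:conj} follows. By Chebyshev's inequality and Koml\'os' theorem, some non-zero value has probability at least $c\,2^n/\sqrt{n!}$. Hence
$$\max_{x\ne0}\Prob\{\det M_n=x\}=\frac{(2+o_n(1))^n}{\sqrt{n!}}.$$
Short null vectors can be counted directly, and this gives the next result.

\begin{theoremB}
There is a universal constant $C$ such that for all $1\le s\le n$,
\begin{multline*}
\Prob\big\{M_n\text{ is singular, and each of its null vectors}\\
\text{has at least $s$ non-zero coordinates}\big\}\le(C/\sqrt s)^n.
\end{multline*}
\end{theoremB}

By Cramer's rule, a dependency among fewer than $s$ sign vectors can be chosen with integer coefficients bounded by $s^{s/2}$. Thus for every $\varepsilon>0$ there is a finite list of coefficient patterns that accounts for the singularity of $M_n$ up to probability $\varepsilon^n$.

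Vu \cite{Vu08} also conjectured that the cheapest way to make $M_n$ singular is, asymptotically, to make two rows agree. Exponential singularity bounds show that order $n/\log n$ changes are needed. Ferber, Luh and McKinley \cite{FLM} proved the analogue of the conjecture for sufficiently rectangular matrices. Theorem~B gives the square case.

\begin{corC}
With probability $1-o_n(1)$, the least number of entries of $M_n$ whose signs must be reversed to obtain a singular matrix is $(1/2+o_n(1))n$.
\end{corC}

We treat only uniform signs, and we do not obtain asymptotics for individual values of the determinant. The numerical exponents have not been optimized.

\section{Proof strategy}

The standard approach exposes $n-1$ rows and estimates the probability that the last row falls into a given hyperplane. A row takes only $2^n$ values, so this does not by itself reach probabilities much below $2^{-n}$. The inversion of randomness in \cite{T} produces superexponentially small exceptional sets of normal vectors, but the small ball probabilities it controls are still at least $2^{-n}$.

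We instead condition on the event in question and measure how much arithmetic information the matrix still carries. Put
$$D:=\log\big(2^{-n}\sqrt{n!}\,\big).$$
Let $S$ be a set of sign matrices of probability $e^{-h}$, and let $M$ be uniform on $S$. Project $\Z^n$ onto the kernel of all but about $n^{0.66}$ rows of $M$. The image is a lattice with roughly $e^D$ points of polynomial length. Mark the images of the remaining rows and of about $n^{0.7}$ coordinate vectors, and record only the linear relations among the marked points. We estimate the Shannon entropy of this record in two ways.

The lower bound (Theorem~\ref{th:entropy}) says that each coordinate vector contributes nearly the maximal entropy $D$, whatever the permutation invariant set $S$, provided $h\le n\log n$. It is proved by induction on the size of a corner of $M$. In each step a coordinate vector is replaced by a new row, and then the same is done for the transpose. Reversing one sign in the new row adds a multiple of a coordinate vector to it and hardly changes its law. So the replacement essentially cannot lower the entropy. If it does not raise the entropy either, then sums of new rows have no more entropy than one row. But a suitable combination of $O(\log n)$ rows is spread over the whole lattice.

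The upper bound (Proposition~\ref{p:resample}) uses that $|\det|$ is constant on $S$. We resample the block formed by the marked rows and columns so as to obtain a second matrix in $S$. This reveals at most about $h$ units of information on $M$. The second matrix imposes a new determinantal equation on the marked points, and the equation removes $D$ units of entropy. The procedure can be repeated for each new group of coordinate vectors. The two bounds are compatible only if $h\ge D-o(n)$.

Several ingredients are borrowed. The entropy inequalities for sums are versions, for dependent variables, of those in \cite{KV,Ruzsa,Tao}. Conditioning on a random number of exchangeable samples to remove correlations is a known device; see \cite{Montanari}. Heights of rational subspaces are used as in \cite{Schmidt}, and Lemma~\ref{l:count} is a crude but uniform counterpart of the counts in \cite{DRS,Katz}. The use of dissociated sets and Cramer's rule in Lemma~\ref{l:approx} is in the spirit of \cite{TV3,NW}. The proof of Theorem~B uses Hal\'asz's sumset argument \cite{Halasz}, the lazy sums of \cite{KKS}, and counting modulo a prime as in \cite{FJLS}.

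\section{Preliminaries}

Throughout, $n$ is large and implied constants are universal. We write $\tO(f)$ for $O(f\log^Cn)$, and $|\cdot|$ for Euclidean length or cardinality. The centered ball of radius $\rho$ is $B(\rho)$. An event is \emph{very likely} if it fails with probability at most $\exp(-cn\log^2n)$ for a universal $c>0$. This property survives intersections of $\exp(O(n\log n))$ events, and conditioning on an event of probability at least $n^{-n}$. We set
$$L:=\lceil6\log_2n\rceil,\qquad K_k:=\exp(n\log^4n/k)\quad(1\le k\le n).$$

We use two standard facts on a random vector $x$ with $q$ independent coordinates. If each coordinate is uniform on two distinct elements of a field, then $x$ lies in a given affine subspace of codimension $k$ with probability at most $2^{-k}$ \cite{Odlyzko}. If $x$ is a uniform sign vector and $P$ is an orthogonal projection of rank $4\le k<q$, then \cite{TV1}
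\begin{equation}\label{eq:dist}
\Prob\big\{\big||Px|-\sqrt k\big|\ge u+1\big\}\le4e^{-u^2/16},\qquad u>0.
\end{equation}
By the first fact, a given square submatrix of $M_n$ has corank at least $k$ with probability at most $2^{n-k^2}$. So, very likely, all square corners have corank $\tO(\sqrt n)$.

\subsection*{Lattices}
For a lattice $\Lambda$ of rank $k\le n$ in a Euclidean space, let $\den\Lambda$ be the reciprocal of its covolume, and let $\lambda_1\le\dots\le\lambda_k$ be its successive minima. The covering radius is at most $k\lambda_k/2$. Comparing volumes gives (L1) below, and packing translates along a sublattice gives (L2).
\begin{itemize}
\item[(L1)] If $\lambda_k\le\rho$, then every ball of radius $\rho$ contains at most $n^{O(k)}\rho^k\den\Lambda$ lattice points, and $|\Lambda\cap B(2n\rho)|\ge\rho^k\den\Lambda$.
\item[(L2)] If $\lambda_d\le\rho\le1$, then $|\Lambda\cap B(\rho)|\le(Cn\rho)^d|\Lambda\cap B(2)|$.
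\item[(L3)] By Minkowski's second theorem, $\Lambda$ has a basis whose product of lengths is at most $n^{O(k)}/\den\Lambda$. The same bound holds for $\lambda_1\cdots\lambda_k$.
\item[(L4)] The dual lattice has covering radius at most $k/\lambda_1$ \cite{Ban}.
\end{itemize}

Let $N$ be an integer matrix with $q\le n$ columns and entries bounded by $n$. Let $P_N$ be the orthogonal projection onto $\ker N$, and define
$$Q(N):=P_N\Z^q,\qquad\hgt(N):=\log\den Q(N).$$
The lattice $Q(N)$ is dual to $\Z^q\cap\ker N$ and is generated by vectors of length at most one. Appending a row $x$ with $P_Nx\ne0$ projects $Q(N)$ along $P_Nx$. Hence it changes the height by
\begin{equation}\label{eq:step}
\log|y|,\quad\text{where $y$ is a primitive vector of $Q(N)$ parallel to $P_Nx$.}
\end{equation}
In particular $\hgt(N)=O(n\log n)$.

\begin{lemma}\label{l:fiber}
Let $\Pi\subset\Z^q$ be a translate of $\{0,2,\dots,2(2^L-1)\}^q$. Every fiber of $P_N$ contains a proportion at most
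$$2/|Q(N)\cap B(2n)|\le2e^{-\hgt(N)}$$
of the points of $\Pi$.
\end{lemma}
\begin{proof}
Reducing modulo the rows of $N$, we find for every $y\in Q(N)$ an integer preimage $\tilde y$ with $|\tilde y|\le|y|+n^3$. The translates of a fiber in $\Pi$ by the vectors $2\tilde y$, $y\in Q(N)\cap B(2n)$, are disjoint. They lie in a box of the same kind with at most $(2^L+4n^3)^q\le2|\Pi|$ points. The second inequality is (L1).
\end{proof}

Note that $(x_1,\dots,x_L)\mapsto\sum_l2^{l-1}x_l$ is a bijection from $L$-tuples of sign vectors onto such a box.

\begin{lemma}\label{l:count}
Let $\Lambda$ be a lattice of rank $t\le n$ generated by vectors in $B(1)$, with $G:=\den\Lambda\le e^{n^2}$. Each of the following conditions holds for at most $n^{O(t^2)}G^{t-1}$ tuples $(y_1,\dots,y_t)$ of points of $\Lambda\cap B(1)$:
\begin{itemize}
\item[(a)] the tuple generates a sublattice of a prescribed finite index;
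\item[(b)] the tuple is linearly dependent, and every non-zero vector of the dual lattice orthogonal to it has length at least $1/\lambda_1(\Lambda)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) We use induction on $t$; the case $t=1$ is clear. Let $x$ be the index and write $y_1=my$, with $y$ primitive and $m\ge1$. The projection of $\Lambda$ along $y$ has density $G|y|\ge1$. The projections of $y_2,\dots,y_t$ generate a sublattice of index $x/m\le G|y|$ in it. Since also $m\le1/|y|$, there are at most $\min(1/|y|,G|y|)$ choices of $m$. A projected point has at most $3/|y|$ lifts in $B(1)$. So the number of tuples is at most
$$3^{t-1}n^{C(t-1)^2}G^{t-2}\sum_{y}\min(|y|^{-2},G),$$
where $y$ runs over the primitive vectors in $B(1)$. At most two of these are shorter than $\lambda_2$. By (L1) and (L2), each of the $O(n^2)$ remaining dyadic ranges of $|y|$ contributes at most $n^{O(t)}G$ to the sum. This completes the induction if $C$ is large.

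(b) The dual vectors orthogonal to the tuple form a lattice of some rank $d\ge1$. Choose a basis of it as in (L3), and round the lengths up to powers of two $\ell_1,\dots,\ell_d$. The part of $\Lambda$ in the span of the tuple has density between $1$ and $n^{O(t)}G/\prod\ell_i$. In particular there are $n^{O(t)}$ choices for $d$ and the $\ell_i$. By (L4), there are at most $n^{O(t)}\ell_i^t/G$ choices for the $i$-th basis vector. By (L1), each basis arises from at most $(n^{O(t)}G/\prod\ell_i)^t$ tuples. The product of these bounds is $n^{O(t^2)}G^{t-d}$.
\end{proof}

\subsection*{Entropy}
We write $\Ent$ for Shannon entropy, with natural logarithms. Besides the chain rule and Pinsker's inequality, we need the following.
\begin{itemize}
\item[(E1)] If $X$ is a function of $U$ and also a function of $U'$, then $\Ent(X)+\Ent(U,U')\le\Ent(U)+\Ent(U')$.
\item[(E2)] Suppose that $X$ has at most $e^T$ possible values given $Y$, and likewise $X'$ given $Y'$. If the laws of $(X,Y)$ and $(X',Y')$ are within $\varepsilon$ in total variation, then $\Ent(X|Y)=\Ent(X'|Y')+O(\varepsilon T+1)$.
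\end{itemize}
For (E2), couple the pairs and condition on whether they agree. All our variables are functions of $O(n^2)$ bits, so it is enough that the bound $e^T$ holds on a very likely event.

\section{Heights of random subspaces}

The purpose of this section is to show that the lattice $Q(N)$ has its typical density outside an event much rarer than those in Theorem~A. A \emph{shifted sign matrix} is the sum of a uniform random sign matrix and a deterministic integer matrix with entries bounded by $n-1$. Its dimensions are at most $n$.

\begin{prop}\label{p:height}
Let $N$ be an $s\times q$ shifted sign matrix, where $s\ge n-n^{0.8}$ and $j:=q-s\ge n^{0.01}$. Assume that the first $\lfloor n-n^{0.8}\rfloor$ rows are not shifted. Then, very likely,
$$\hgt(N)=D+\tO(n/j+n^{0.9}).$$
\end{prop}

We first limit the effect that a single row can have.

\begin{lemma}\label{l:approx}
Let $N$ be a shifted sign matrix with $q$ columns. The following is very likely. Whenever $N'$ consists of $q-k$ linearly independent rows of $N$, with $k\ge1$, and $\theta^\top N'$ is within $1/K_k$ of $\Z^q$, the vector $\theta$ is within $K_k^{-1+o(1)}$ of a rational vector with common denominator at most $K_k^{o(1)}$.
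\end{lemma}
\begin{proof}
Put $\varepsilon=1/K_k$, $s=q-k$ and $r=\lceil3n\log^2n/k\rceil$, so that $n^r=K_k^{o(1)}$. Fix the set of rows and a set of $s$ columns, and condition on the resulting square matrix $N_0$, assumed invertible. The set of $\theta\in\R^s/\Z^s$ with $\theta^\top N_0$ within $\varepsilon$ of $\Z^s$ is a union of $|\det N_0|$ ellipsoids. Their semiaxes are $\varepsilon/\sigma_i$, where the $\sigma_i$ are the singular values of $N_0$. So this set contains an $\varepsilon$-net of cardinality at most $\prod_iCn\max(\sigma_i,1)\le n^{4n}$.

For a point $\theta$ of the net, call a set of coordinates \emph{free} if the subset sums of the corresponding numbers $2\theta_i$ are more than $3n^2\varepsilon$ apart modulo one. If there is a free set of size $r$, then each of the $k$ other columns has scalar product with $\theta$ within $(n^2+1)\varepsilon$ of $\Z$ with probability at most $2^{-r}$. Since $4^nn^{4n}2^{-rk}\le e^{-n\log^2n}$, we may discard all such net points.

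For any other net point, take a maximal free set, and let $\theta'$ be the corresponding subvector of $2\theta$. Maximality gives
$$2\theta=W\theta'+O(n^3\varepsilon)\pmod{\Z^s},$$
where $W$ has entries in $\{0,\pm1\}$, has fewer than $r$ columns, and contains an identity matrix. The integer matrix $N_0^\top W$ has independent columns and maps $\theta'$ to within $n^{O(1)}\varepsilon$ of $\Z^s$. Apply Cramer's rule to an invertible maximal submatrix. It shows that $\theta'$, and hence $\theta$, is within $n^{O(r)}\varepsilon$ of a rational vector with denominator $n^{O(r)}$.
\end{proof}

\begin{cor}\label{c:approx}
On the event of Lemma~\ref{l:approx}, let $N'$ consist of any set of rows of $N$, let $1\le k\le q-\rank N'$, and put $K=K_k$. Then:
\begin{itemize}
\item[(a)] $\lambda_1(Q(N'))\ge1/K$;
\item[(b)] there is a positive integer $m\le K$ such that every integer vector $y$ in the column space of $N'$ satisfies $my\in N'\Z^q$, and $y=N'u$ for some real $u$ with $|u|\le K|y|$;
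\item[(c)] if the rows of $N'$ are dependent, they satisfy a non-zero integer relation of length at most $K^2$.
\end{itemize}
\end{cor}
\begin{proof}
We may take $k=q-\rank N'$. Let $N''$ be a maximal independent set of rows of $N'$. Suppose $y\in\Z^q$ is within $1/K$ of $\theta^\top N''$, and let $\theta_0$ be the rational vector given by the lemma. Then $y-\theta_0^\top N''$ has denominator $K^{o(1)}$ and length $K^{-1+o(1)}$, so it vanishes. This proves (a).

The same argument shows that every $\theta$ with $\theta^\top N''\in\Z^q$ has denominator at most $K^{o(1)}$. These vectors represent the characters of the cokernel of $N''$, so that group has exponent $m\le K$. Next, the least singular value of $N''$ exceeds $K^{-2/3}$. Otherwise a left singular vector of length $K^{-1/3}$ would contradict the lemma. These two facts give (b), since a vector in the column space of $N'$ is determined by its coordinates in the rows of $N''$. They give (c) when a remaining row is written as $\theta^\top N''$.
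\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:height}]
Expose the rows in order, and stop if Corollary~\ref{c:approx}(a) fails for the exposed rows. At a given step, $P$, $Q$ and $k$ denote the current projection, lattice and rank of the lattice, and $x$ is the next row.

\emph{The first $\lfloor n-2n^{0.8}\rfloor$ rows.} Here $k\ge n^{0.8}$. After the first step we have $Px/2\in Q$, since $x$ is congruent to the first row modulo two. Call the step \emph{regular} if $Px/2$ is primitive and $\big||Px|/\sqrt k-1\big|\le n^{-0.1}$. For a prime $p$, we have $Px/2\in pQ$ with probability at most $2^{-k}$. If $Px\ne0$, only primes $p\le nK_k$ can occur. Together with \eqref{eq:dist}, this shows that a step is irregular with conditional probability at most $\exp(-cn^{0.6})$.

Very likely, then, at most $\sqrt n$ steps are irregular. By \eqref{eq:step}, each of them changes the height by $\tO(n^{0.2})$. If the $i$-th step is regular, it adds $\log(\sqrt k/2)+O(n^{-0.1})$, where $k=q-i+O(\sqrt n)$. The height at the end of this stage is therefore $D+O(n^{0.9})$.

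\emph{The remaining rows.} There are $O(n^{0.8})$ of them, and now $j\le k=O(n^{0.8})$. Each raises the height by at most $2\log n$. Let $\Delta$ be the amount by which a step lowers it. We also stop if the height falls below $3n$. We claim that, conditionally on the past,
\begin{equation}\label{eq:drop}
\Prob\{\Delta\ge\delta\}\le\exp(-k\delta/\log^{10}n)\qquad\text{for }\delta\ge\log^2n.
\end{equation}

By (L3), $\sum_i\log(1/\lambda_i(Q))\ge2n$, and each term is at most $\log K_k$. Hence at least $d:=\lceil k/\log^4n\rceil$ of the minima are at most $e^{-n/k}$. Fix $\log^2n\le\delta\le n/k$ and an integer $m\ge1$. Let $\pi$ be the probability that $Px\in m(Q\cap B(e^{-\delta}))$. If this holds for $L$ independent copies $x_l$ of $x$, then $P\sum_l2^{l-1}x_l$ lies in $m(Q\cap B(2^Le^{-\delta}))$. Lemma~\ref{l:fiber} and (L2) give
$$\pi^L\le2(Cn2^Le^{-\delta})^d,\qquad\text{so that}\quad\pi\le e^{-d\delta/(2L)}.$$
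The event $\delta\le\Delta<\delta+1$ is covered by the values $m\le n^2e^{\delta+1}$. The event $\Delta\ge n/k$ is covered by $m\le n^2K_k$, with $\delta=n/k$. Finally, $\Delta\le(n/k)\log^4n$ always. Since $k\ge n^{0.01}$, summing these bounds proves \eqref{eq:drop}.

By \eqref{eq:drop}, the variable $\exp\big(j\Delta\mathbf 1_{\{\Delta\ge\log^2n\}}/(2\log^{10}n)\big)$ has conditional mean at most $2$. By Markov's inequality, the total loss of height is very likely $\tO(n/j+n^{0.8})$. In particular, it is very likely that we never stop.
\end{proof}

\section{Entropy of linear relations}

In this section, $S$ is any set of $n\times n$ sign matrices which is invariant under permutations of rows and of columns and satisfies
$$\Prob\{M_n\in S\}=e^{-h},\qquad h\le n\log n.$$
The matrix $M$ is uniform on $S$. Very likely events for $M_n$ are very likely for $M$. We set
$$a:=\lceil n^{0.7}\rceil,\qquad b:=\lceil n^{0.66}\rceil.$$

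A \emph{window} is a quadruple $w=(r,r';c,c')$ with $r\le r'\le n$ and $c\le c'\le n$. Truncate all rows of $M$ to the first $c'$ columns. Let $N_w$ consist of the first $r$ rows, and write $P=P_{N_w}$ and $Q=Q(N_w)$. The \emph{marks} of $w$ are the images under $P$ of the rows with indices in $(r,r']$ and of the coordinate vectors $\mathbf e_j$, $j\in(c,c']$. Let $\Rel_w$ be the rational vector space of linear relations among the marks, and put
$$F(w):=\Ent(\Rel_w).$$
The main result of the section is the following.

\begin{theorem}\label{th:entropy}
We have $F(n-5b,n;\,n-a-3b,n)\ge a\big(D-\tO(n^{0.96})\big)$.
\end{theorem}

We begin with three lemmas on windows.

\begin{lemma}\label{l:dual}
The space $\Rel_w$ determines, and is determined by, the space of relations of $M^\top$ in the window $(c,c';r,r')$. Moreover, $F$ does not decrease when either of the intervals $(r,r']$, $(c,c']$ is enlarged.
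\end{lemma}
\begin{proof}
Work in the $r'\times c'$ corner of $M$. The orthogonal complement of $\Rel_w$ consists of the vectors $((Mv)_{(r,r']},v_{(c,c']})$, where $v$ is orthogonal to the first $r$ rows. Up to the order and signs of the two blocks, these are exactly the relations for $M^\top$. Decreasing $r'$ or increasing $c$ deletes marks, and so cannot increase $F$. The other two cases follow by transposition.
\end{proof}

If there are $\mu$ marks, we identify their rational span with $\Q^\mu/\Rel_w$. For $y\in Q$, let $[y]$ be the corresponding element of this quotient when $y$ is in the span, and let $[y]=0$ otherwise. If a new mark $y$ lies in the span, the enlarged space of relations carries the same information as the pair $(\Rel_w,[y])$.

Suppose $r'>c$, and put $K=K_{r'-c}$. Let $\Gamma$ be the lattice generated by the marks. Define a Euclidean norm on their span by letting $\|y\|$ be $K^{-2}$ times the least length of a real coefficient vector representing $y$. In the quotient description, both $\Gamma$ and $\|\cdot\|$ depend on $\Rel_w$ alone. All our windows have at most $n$ marks, so
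\begin{equation}\label{eq:norms}
|y|\le nK^2\|y\|.
\end{equation}

\begin{lemma}\label{l:list}
Very likely there is a positive integer $m\le K$ with the following property: every $y\in Q$ in the span of the marks belongs to $\Lambda:=m^{-1}\Gamma$, and satisfies $\|y\|\le1$ if $|y|\le n^2$. For every $m\le K$, the density of $\Lambda$ and its number of points in the unit ball, both with respect to $\|\cdot\|$, are at most
$$\exp\big(\hgt(N_w)+O(k\log K)\big),\qquad k:=\rank Q.$$
\end{lemma}
\begin{proof}
Take an integer preimage of $y$ of length at most $|y|+n^3$. Its first $c$ coordinates lie in the row space of the $r'\times c$ corner of $M$. Apply Corollary~\ref{c:approx}(b) to the transpose of this corner, and correct the other coordinates using the $\mathbf e_j$, $j\in(c,c']$. This proves the first assertion. The second follows from $m\Lambda\subset Q$, \eqref{eq:norms} and (L1).
\end{proof}

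Call a window \emph{admissible} if
$$r,c\ge n-n^{0.8},\qquad r',c'\le n-2b,\qquad r'-c,\ c'-r\in[b,2a].$$
For such a window, very likely $k=O(a)$. By Lemma~\ref{l:list}, very likely a new mark then has at most
\begin{equation}\label{eq:list}
\exp\big(\tO(an/b)\big)=\exp\big(\tO(n^{1.04})\big)
\end{equation}
possible effects on the relations. This remains true after $O(L)$ marks have been added.

\begin{lemma}\label{l:flip}
Reversing one given entry of the $(n-b)\times(n-b)$ corner of $M$ changes the law of that corner by $\tO(n^{-0.16})$ in total variation. Let $w$ be admissible. Then, with probability $1-\tO(n^{-0.16})$, both $P\mathbf e_c$ and the image of row $r'+1$ lie in the span of the marks.
\end{lemma}
\begin{proof}
Let $\log2-\eta$ be the entropy of an entry of the corner given the rest of the corner. Expose the entries $(i,j)$ with $i,j\ge n-b$ after all other entries of $M$. By permutation invariance, each of them has conditional entropy at most $\log2-\eta$. Since $\Ent(M)=n^2\log2-h$, we get $\eta\le h/b^2$. Pinsker's inequality gives the first assertion.

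The image of row $r'+1$ is outside the span precisely when that row raises the rank of the $r'\times c$ corner. By exchangeability, the probability of this event is non-increasing in $r'$. So it is at most the expected corank of the $c\times c$ corner divided by $r'-c$, which is $\tO(\sqrt n/b)$. By the first assertion, the same holds for the row with its $c$-th entry reversed. The two rows differ by $\pm2\mathbf e_c$.
\end{proof}

Next we compare the entropy of a new row with that of a new coordinate vector. For a window $w$ and $0\le i\le L$, set
\begin{align*}
z_i&:=F(r,r'+i+1;c,c')-F(r,r'+i;c,c'),\\
e_i&:=F(r,r'+i;c-1,c')-F(r,r'+i;c,c').
\end{align*}
For the rest of the section, $\approx$, $\lesssim$ and $\gtrsim$ denote relations that hold up to an additive error $\tO(n^{0.9})$.

\begin{prop}\label{p:gain}
For every admissible window, $e_1\lesssim z_0$ and
$$D-z_0\lesssim CL^2\gamma,\qquad\text{where }\gamma:=(z_0-e_2)+(z_0-z_L).$$
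\end{prop}
\begin{proof}
Let $x_0,\dots,x_L$ be the rows $r'+1,\dots,r'+L+1$, and let $\varepsilon_i$ be minus the $c$-th entry of $x_i$. Put
$$Z_i:=[\varepsilon_iPx_i],\qquad E:=[2P\mathbf e_c].$$
All entropies in this proof are conditional on $\Rel_w$. When the vectors involved lie in the span of the marks, $\varepsilon_i(Z_i+E)$ is the class of $x_i$ with its $c$-th entry reversed. The signs $\varepsilon_i$ carry entropy $O(L)$. Thus Lemma~\ref{l:flip}, \eqref{eq:list} and (E2) give
\begin{equation}\label{eq:inputs}
\begin{gathered}
\Ent(Z_j\,|\,\text{any $i$ other $Z$'s})\approx z_i,\qquad
\Ent(E\,|\,\text{any $i$ of the $Z$'s})\approx e_i,\\
\Ent(Z_j+E)\approx z_0.
\end{gathered}
\end{equation}
The errors here are $\tO(n^{1.04-0.16})$. Since $\Ent(Z_0+E)\ge\Ent(E|Z_0)$, we obtain $z_0\gtrsim e_1\gtrsim e_2$. Also $z_0\gtrsim z_i\gtrsim z_L$. In particular, both summands of $\gamma$ are $\gtrsim0$.

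For a linear combination $X$ of the $Z_i$, write $\phi(X):=\Ent(X)-z_0$. We apply (E1) in three ways.

First, $Z_0-Z_1$ is a function of $(Z_0,Z_1)$ and of $(Z_0+E,Z_1+E)$. Therefore $\Ent(Z_0-Z_1)+e_2\lesssim2z_0$, which gives
\begin{equation}\label{eq:r1}
\phi(Z_0-Z_1)\lesssim\gamma.
\end{equation}

Second, let $X=Z_0-\sum_{0<i<j}m_iZ_i$. Then $X-mZ_j$ is a function of $(X,Z_j)$ and of $(Z_0-mZ_j,Z_1,\dots,Z_{j-1})$, and these two tuples together determine $Z_0,\dots,Z_j$. As $\Ent(Z_0,Z_j|Z_1,\dots,Z_{j-1})\gtrsim2z_L$, we get
\begin{equation}\label{eq:r2}
\phi(X-mZ_j)\lesssim\phi(X)+\phi(Z_0-mZ_j)+2\gamma.
\end{equation}

Third, suppose that a combination $X$ of $Z_0,Z_1$ is a function of two combinations $X',X''$ of $Z_0,Z_1,Z_2$, where $X''=Z_2-mZ_1$. Then $\Ent(X)+\Ent(Z_2|Z_0,Z_1)\le\Ent(X')+\Ent(X'')$, so
\begin{equation}\label{eq:r3}
\phi(X)\lesssim\phi(X')+\phi(X'')+\gamma.
\end{equation}

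The $Z_i$ are exchangeable. Combining \eqref{eq:r1}--\eqref{eq:r3} with the identities
\begin{align*}
Z_0-2Z_1&=(Z_0-Z_1-Z_2)+(Z_2-Z_1),\\
Z_0-2mZ_1&=(Z_0-2Z_2)+2(Z_2-mZ_1),
\end{align*}
we obtain by induction $\phi(Z_0-2^{l-1}Z_1)\lesssim Cl\gamma$ for $1\le l\le L$. Then \eqref{eq:r2} yields
\begin{equation}\label{eq:big}
\Ent\Big(Z_0-\sum_{l=1}^L2^{l-1}Z_l\Big)\lesssim z_0+CL^2\gamma.
\end{equation}

It remains to show that the left side is $\gtrsim D$. Condition on the first $r'+1$ rows of $M$. By exchangeability and the chain rule, each of the next $L$ rows has entropy within $h/b$ of the maximum, given its predecessors. Hence $Y:=\sum_{l=1}^L2^{l-1}\varepsilon_lx_l$ has conditional entropy at least $Lc'\log2-L(h/b+1)$. By Lemma~\ref{l:fiber}, the conditional entropy of $PY$ is at least
$$\Exp\,\hgt(N_w)-L(h/b+1)-1,$$
and this is $\gtrsim D$ by Proposition~\ref{p:height}. Given the exposed rows, the variable in \eqref{eq:big} determines $PY$ outside an event of probability $\tO(n^{-0.16})$. An application of (E2) finishes the proof.
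\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:entropy}]
Let $u,v$ be independent and uniform on $\{0,\dots,b-1\}$. For integers $\tau$ between $n-3b-n^{0.75}$ and $n-3b$, define
$$\Psi_\tau:=\Exp_{u,v}\,F(\tau-2b,\tau+u;\,\tau-a,\tau+v).$$
We pass from $\tau$ to $\tau+1$ by increasing $c$, $r'$, $r$ and $c'$ by one, in this order. The first two moves change $F$ by $z_0-e_0$, evaluated at the admissible window reached after the first move. By Lemma~\ref{l:dual}, the last two change it by the analogous quantity $z_0'-e_0'$ for $M^\top$.

Use bars for averages over $u,v$. Shifting $u$ or $v$ by at most $L$ changes an averaged increment by $\tO(n^{1.04}/b)$, in view of \eqref{eq:list}. Thus $\bar z_L\approx\bar z_0$, $\bar e_2\approx\bar e_0$ and $\bar e_1'\approx\bar e_0'$. Proposition~\ref{p:gain} now gives
$$\bar z_0'-\bar e_0'\gtrsim0,\qquad D-\bar e_0\lesssim T(\bar z_0-\bar e_0),\qquad T:=CL^2+1.$$
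Consequently $\Psi_{\tau+1}-\Psi_\tau\gtrsim(D-\bar e_0)/T$.

Now build the window at time $\tau$ by lowering $c$ from $\tau-b$ to $\tau-a$, one step at a time. All windows on the way are admissible. By \eqref{eq:inputs}, each increment of $F$ is approximately the entropy of a further coordinate vector given the current relations. Columns are exchangeable, and conditioning reduces entropy. So each increment is $\gtrsim$ the last one, which is $e_0$. Hence $\bar e_0\lesssim\Psi_\tau/(a-b)$.

For $\delta_\tau:=D-\Psi_\tau/(a-b)$ we have shown that
$$\delta_{\tau+1}\le\Big(1-\frac1{T(a-b)}\Big)\delta_\tau+\frac{\tO(n^{0.9})}{a-b}.$$
Initially $\delta_\tau\le D$, and the number of steps is about $n^{0.75}$, which exceeds $Ta\log^2n$. So $\delta_{n-3b}\le\tO(n^{0.9})$. Every window at time $n-3b$ is contained in the window of the theorem. The result follows from Lemma~\ref{l:dual}, since $bD/a=\tO(n^{0.96})$.
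\end{proof}

\section{Proof of Theorem~A}

Fix $x$, and let $S$ be the set of sign matrices with determinant $\pm x$ and with no integer null vector of length at most $\exp(n^{0.995})$. Write its probability as $e^{-h}$. We may assume $h\le n\log n$, so that the previous section applies. Put $t:=\lceil n^{0.01}\rceil$. Let $\Rel_\alpha$ be the space of relations of the window $(n-5b,n;n-\alpha,n)$, and let $\mathcal W$ be the submatrix of $M$ in the last $5b$ rows and the last $a+3b$ columns.

\begin{prop}\label{p:resample}
For $n^{0.68}\le\alpha\le a+3b-t$,
$$\Ent(\Rel_{\alpha+t}\,|\,\Rel_\alpha,\mathcal W)\le(t-1)D+h+\tO(n^{0.99}).$$
\end{prop}
\begin{proof}
We use the notation of Lemma~\ref{l:list} for the window of $\Rel_\alpha$, so $K=K_\alpha$. By Corollary~\ref{c:approx}(c) and the definition of $S$, very likely the first $n-5b$ rows of $M$ are independent, and so are the first $n-\alpha$ columns. Then $Q$ has rank $5b$, the marks span it, and $Q\subset\Lambda$. By Proposition~\ref{p:height} and Lemma~\ref{l:list}, very likely
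\begin{equation}\label{eq:den}
\log\den\Lambda\le D+\tO(n^{0.98}).
\end{equation}
Let $j_1,\dots,j_t$ be the new columns and put $E_l=[P\mathbf e_{j_l}]$. We have to bound the conditional entropy of $(E_1,\dots,E_t)$.

\emph{Step 1: a second matrix.} Let $\mathcal B$ be the block of positions in the last $5b$ rows and the last $\alpha+t$ columns. Let $\mathcal B_0\subset\mathcal B$ consist of the positions $(n-t+l,j_{l'})$, $1\le l,l'\le t$. The block $\mathcal B$ contains at least $\alpha b/t^2$ disjoint permuted copies of $\mathcal B_0$. So, given the entries outside $\mathcal B$, the entropy of $M|_{\mathcal B_0}$ is within $ht^2/(\alpha b)=\tO(n^{-0.32})$ of the maximum.

Let $\xi$ be the restriction of $M$ to the positions outside $\mathcal B\setminus\mathcal B_0$. Let $\xi'$ be obtained from $\xi$ by reversing the $t$ entries $(n-t+l,j_l)$. By Pinsker's inequality, the laws of $\xi$ and $\xi'$ are within $\tO(n^{-0.16})$. Call such a partial matrix \emph{rich} if a proportion at least $e^{-h}/n$ of its completions belong to $S$. Then $\xi$ is rich with probability at least $1-1/n$.

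If $\xi'$ is rich, let $M'$ be a uniformly chosen completion of $\xi'$ in $S$. Otherwise let $M'$ be a uniformly chosen unrestricted completion. The law of $M'$ is within $\tO(n^{-0.16})$ of that of $M$. Given $M$, every value of $M'|_{\mathcal B}$ has probability at most $ne^h2^{t^2-|\mathcal B|}$. So the mutual information between $M$ and $M'|_{\mathcal B}$ is at most $h+t^2+\log n$. With $\mathcal F:=(\Rel_\alpha,\mathcal W,M'|_{\mathcal B},m)$, it follows that
\begin{equation}\label{eq:info}
\Ent(E_1,\dots,E_t\,|\,\Rel_\alpha,\mathcal W)\le h+\Ent(E_1,\dots,E_t\,|\,\mathcal F)+\tO(n^{0.32}).
\end{equation}
Below, \emph{known} means determined by $\mathcal F$, in the quotient description of the span of the marks.

\emph{Step 2: elimination.} The matrices $M$ and $M'$ agree outside $\mathcal B$. Hence the image $y_l\in Q$ of row $n-t+l$ of $M'$ is $\pm2E_l$ plus a known vector, with a known sign. It suffices to count the possible tuples $(y_1,\dots,y_t)$.

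The image of any other row of $M'$ meeting $\mathcal B$ is a known vector plus a known $\{0,\pm2\}$-combination of the $E_l$. Subtract from each such row the $\{0,\pm1\}$-combination of the last $t$ rows which cancels the $E_l$. Let $N$ be the $(n-t)\times n$ matrix formed by the first $n-5b$ rows and these modified rows. The images of the modified rows in $Q$ are known. Let $U$ be their span.

There are at most $3^{5bt}\le e^n$ choices of the coefficients. Apply a fixed choice to $M_n$ and condition on the last $t$ rows; the result is a shifted sign matrix as in Proposition~\ref{p:height}. A union bound shows that the conclusions of Proposition~\ref{p:height} and Corollary~\ref{c:approx} very likely hold for all choices at once. This transfers to $M$, and then to $M'$ up to the total variation error. So with probability $1-\tO(n^{-0.16})$ we have $M'\in S$ and
\begin{equation}\label{eq:N}
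\hgt(N)\ge D-\tO(n^{0.99}),\qquad\lambda_1(Q(N))\ge1/K_t,\qquad\rank N=n-t.
\end{equation}
For the rank, note that a dependency among the rows of $N$ would give, by Corollary~\ref{c:approx}(c), an integer null vector of $M'$ of length at most $nK_t^2<\exp(n^{0.995})$. By Lemma~\ref{l:list}, the exceptional event contributes only $\tO(tn^{0.84})$ to the entropy. We work on its complement.

\emph{Step 3: counting.} Let $\bar\Lambda$ be the image of $\Lambda$ modulo $U$, with the quotient of the norm $\|\cdot\|$. This is a known lattice of rank $t$, generated by vectors in the unit ball. The quotient space is naturally identified with $\ker N$, and then
$$Q(N)\subset\bar\Lambda\subset m^{-1}Q(N).$$
The images of all the $\mathbf e_j$ lie in the unit ball, so $\|y\|\le\sqrt n\,|y|$ on $\ker N$. Together with \eqref{eq:norms} and \eqref{eq:N}, this gives
\begin{equation}\label{eq:bar}
\log\den\bar\Lambda\ge D-\tO(n^{0.99}),\qquad1/\lambda_1(\bar\Lambda)\le nK^3K_t=\exp\big(\tO(n^{0.99})\big).
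\end{equation}
The lattice $\Lambda\cap U$ is spanned by vectors in the unit ball, and
$$\den\Lambda=\den(\Lambda\cap U)\,\den\bar\Lambda.$$
In particular $\den\bar\Lambda\le\den\Lambda\le e^{n^2}$. The images $\bar y_l\in\bar\Lambda$ also lie in the unit ball. We check that they satisfy one of the conditions of Lemma~\ref{l:count}.

Suppose $x\ne0$. Since $|\det M'|=|\det M|$, the images of the last $5b$ rows of $M'$ span the same volume as those of $M$, and the latter volume is known. The modified rows also span a known volume. Hence the $\bar y_l$ generate a sublattice of known index, and condition (a) holds.

Suppose $x=0$. Then the $\bar y_l$ are dependent, because $M'$ is singular and $N$ has independent rows. A non-zero vector of the dual of $\bar\Lambda$ orthogonal to them defines an integer null vector of $M'$. Each coordinate of this null vector is bounded by the length of the dual vector. That length is therefore at least $\exp(n^{0.995})/n$, and condition (b) holds by \eqref{eq:bar}.

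In both cases there are at most $n^{O(t^2)}(\den\bar\Lambda)^{t-1}$ possible tuples $(\bar y_l)$. By (L1), each $\bar y_l$ has at most $n^{O(b)}\den(\Lambda\cap U)$ lifts in the unit ball. So the number of possible tuples $(y_l)$ is at most
$$n^{O(bt)}\,\frac{(\den\Lambda)^t}{\den\bar\Lambda}\le\exp\big((t-1)D+\tO(n^{0.99})\big),$$
by \eqref{eq:den} and \eqref{eq:bar}. Inserting this into \eqref{eq:info} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Choose $\alpha_0\in[n^{0.68},n^{0.68}+t)$ congruent to $a+3b$ modulo $t$. The orthogonal complement of $\Rel_{\alpha_0}$ is spanned by the image of $\Z^n\cap\ker N_w$ under an integer matrix of norm at most $n$, where $w$ is the corresponding window. By (L3), it is spanned by $O(b)$ integer vectors whose product of lengths is $n^{O(n)}$, at least on a very likely event. These vectors have $O(\alpha_0)$ coordinates. Hence $\Ent(\Rel_{\alpha_0})=\tO(n^{1.68})$. Also $\Ent(\mathcal W)=O(ab)$.

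Apply Proposition~\ref{p:resample} at most $a/t$ times, and compare the result with Theorem~\ref{th:entropy}:
$$a\big(D-\tO(n^{0.96})\big)\le\Ent(\Rel_{a+3b})\le\tO(n^{1.68})+\frac at\big((t-1)D+h+\tO(n^{0.99})\big).$$
Multiplying by $t/a$ gives $h\ge D-\tO(n^{0.99})$, which implies the theorem.
\end{proof}

\section{Proofs of Theorem~B and Corollary~C}

Since $2^n\exp(n^{0.995})/\sqrt{n!}\le(C/\sqrt n)^n$, Theorem~B follows from Theorem~A and the next lemma, applied to $M_n$ and to $M_n^\top$. Small values of $n$ are absorbed into the constant.

\begin{lemma}\label{l:short}
Let $1\le s\le n$. The probability that $M_nv=0$ for some $v\in\Z^n$ with $|v|\le\exp(n^{0.995})$ and at least $s$ non-zero coordinates is at most $(C/\sqrt s)^n$.
\end{lemma}
\begin{proof}
Let $\eta_i$ be independent variables, equal to $0$ with probability $3/4$ and to each of $\pm1$ with probability $1/8$. Put $\rho(v)=\Prob\{\sum\eta_iv_i=0\}$. For an odd prime $p$, put
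$$\rho_p(v):=\Prob\Big\{\sum_i\eta_iv_i\equiv0\pmod p\Big\}=\frac1p\sum_{\theta\in\mathbb F_p}\prod_i\psi(\theta v_i),$$
where $\psi(z):=1-\frac12\sin^2(\pi z/p)$. Since $|\cos(\pi z/p)|\le\psi(z)$, a uniform sign vector is orthogonal to $v$ modulo $p$ with probability at most $\rho_p(v)$.

We first choose the modulus. The largest atom of $\sum\eta_iv_i$ is at zero, so $\rho(v)\ge1/(3n|v|)$. Take a power of two $X$ with $n^2\le X\rho(v)<2n^2$; there are at most $n$ possible values of $X$. A uniformly chosen prime $p\in(X,2X]$ divides a given non-zero integer of size at most $n|v|$ with probability $O(n/X)$. By Markov's inequality, at least half of these primes satisfy
\begin{equation}\label{eq:good}
n^2\le p\rho_p(v)\le20n^2,\qquad|\{i:v_i\not\equiv0\pmod p\}|\ge s/2.
\end{equation}
Averaging over $p$, we see that it suffices to prove $\sum_v\rho_p(v)^n\le(C/\sqrt s)^n$. Here $p$ is a fixed prime with $2\log n\le\log p\le2n^{0.995}$, and the sum is over the $v\in\mathbb F_p^n$ satisfying \eqref{eq:good}.

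At the cost of a factor $2^n$, assume that the support of $v$ is $\{1,\dots,d\}$, where $d\ge s/2$. H\"older's inequality gives $\rho_p(v)\le p^{-1}\sum_\theta\psi(\theta)^d\le C/\sqrt d$. Write
$$\rho_j:=\rho_p(v_1,\dots,v_j),\qquad\gamma_j:=1-\rho_j/\rho_{j-1}.$$
Call $j\le d$ \emph{large} if $\gamma_j>1/8$, and \emph{small} otherwise. As $\rho_d\ge1/p$, at most $8\log p$ indices are large. We fix their set at the cost of another factor $2^n$.

Given $v_1,\dots,v_{j-1}$, let $A_\gamma$ be the set of values of $v_j$, including zero, for which $\gamma_j\le\gamma$. The number $\gamma_j$ is the mean of $\frac12\sin^2(\pi\theta v_j/p)$ with weights proportional to $\prod_{i<j}\psi(\theta v_i)$. Hence the $k$-fold sumset of $A_\gamma$ lies in $A_{k^2\gamma}$. If $z\in A_{1/8}$, Fourier inversion gives $\Prob\{\sum_{i<j}\eta_iv_i\equiv z\}\ge\rho_{j-1}/2$. Thus $|A_{1/8}|\le2/\rho_{j-1}<p$. The Cauchy--Davenport theorem now yields
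\begin{equation}\label{eq:CD}
|A_\gamma\setminus\{0\}|\le C\sqrt\gamma/\rho_{j-1}\qquad(\gamma\le1/8).
\end{equation}

Let $j_1<\dots<j_{d'}$ be the small indices. For each $k$ we have $\rho_d\le\rho_{j_k-1}\exp(-\sum_{k'\ge k}\gamma_{j_{k'}})$. Therefore
$$\rho_p(v)^d\le(20n^2/p)^{d-d'}\prod_{k=1}^{d'}\rho_{j_k-1}\,e^{-k\gamma_{j_k}}.$$
Sum over the coordinates, from the last to the first. A large index contributes at most $20n^2$. By \eqref{eq:CD} and a dyadic decomposition in $\gamma$, the index $j_k$ contributes at most $C/\sqrt k$. Since $d-d'=O(n^{0.995})$, the sum of $\rho_p(v)^d$ is at most $C^n/\sqrt{d!}$. The remaining $n-d$ factors $\rho_p(v)$ are each at most $C/\sqrt d$. The total is at most $(C/\sqrt d)^n$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~C]
At most $n/2$ changes make the first two rows equal or opposite. For the lower bound, fix $\varepsilon\in(0,1/2)$ and put $s=\lceil n^{1-\varepsilon}\rceil$. Suppose that at most $(1/2-\varepsilon)n$ changes produce a singular matrix.

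There are at most $C^nn^{(1/2-\varepsilon)n}$ sets of changes, and each fixed set preserves the law of $M_n$. By Theorem~B, the probability that one of them produces a singular matrix all of whose null vectors have at least $s$ non-zero coordinates is at most $C^nn^{-\varepsilon n/2}=o_n(1)$.

Otherwise, after transposing if necessary, there is a set of $s$ columns on which the unchanged rows of $M_n$ span a proper subspace. There are at least $(1/2+\varepsilon)n$ such rows. The columns, and fewer than $s$ rows spanning the subspace, can be chosen in $e^{o(n)}$ ways. The other rows fall into the subspace independently, each with probability at most $1/2$. By Hoeffding's inequality, this case has probability at most $\exp(-2\varepsilon^2n+o(n))$.
\end{proof}

\end{document}
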